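\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Holomorphic sections of Riemannian twistor spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the holomorphic sections of the twistor space, that is, the orthogonal complex structures, over all compact conformally flat six-manifolds and over the complement in $S^6$ of any closed set of zero area. Only flat manifolds and Hopf manifolds occur in the compact case, and every orthogonal complex structure on $\R^6$ is a warped product.
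\end{abstract}

\maketitle

\section*{Introduction}

The twistor space of a conformally flat $2n$-manifold is a complex manifold which turns differential equations on the base into holomorphic objects. For linear equations this is the Penrose transform of Hitchin [H] and Murray [M], whose inverse was written down by Inoue [I]. The simplest nonlinear instance concerns the holomorphic sections of the twistor fibration. These are the orthogonal complex structures on the base, and one wants to know what they are and which manifolds carry them.

In dimension four the answers are known. Wood [W] proved that an orthogonal complex structure on $\R^4$ is constant. Salamon and Viaclovsky [SV] classified those on the complement in $S^4$ of a closed set of zero length. Pontecorvo [P] classified the compact conformally flat Hermitian surfaces.

Much less is known in higher dimensions. There is no orthogonal complex structure on the round $S^6$ (Blanchard [B], LeBrun [L]), nor on a compact conformally flat manifold of negative type (Gauduchon [G]). On the other hand, every meromorphic function on $\C$ defines one on $\R^6=\C\times\R^4$, called a warped product. Borisov, Salamon and Viaclovsky [BSV] proved that a structure of \emph{finite energy} on $S^6$ minus a finite set is a warped product given by a rational function. Finite energy makes the graph algebraic, and their proof rests on this. Khan, Yang and Zheng [KYZ] showed that only warped products occur on flat six-tori.

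In this paper we solve both classification problems in dimension six.

\begin{itemize}
\item Let $K\subset S^6$ be a nonempty closed set of two-dimensional Hausdorff measure zero. Every orthogonal complex structure on $S^6\setminus K$ extends to the complement of one point and is a warped product there (Theorem \ref{six}). No growth condition is imposed, and the condition on $K$ is sharp.
\item A compact conformally flat Hermitian manifold of real dimension six is either a Hopf manifold with its standard structures, or is conformal to a finite quotient of a flat torus with a warped product structure (Theorem \ref{compact}).
\end{itemize}

To our knowledge both statements are new, the first already when $K$ is a point.

Most of the argument works for all $n\ge3$. It shows that every orthogonal complex structure on $\R^{2n}$ is balanced (Theorem \ref{pole}), and that on a flat torus of any dimension it is a warped product (Theorem \ref{torus}). For compact manifolds with $n\ge4$ we obtain only the restriction in Theorem \ref{exponent}, not a full classification.

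The method uses the incidence relation which underlies the Penrose transform. A complex point $y\in\C^{2n}$ determines a deformed twistor fibre, which lies over a round sphere of codimension two. If this sphere avoids $K$, we show that the deformed fibre meets the section exactly once and transversally. The failure of transversality is measured by a polynomial of degree at most $n-1$. When $K$ has zero area, this polynomial is forced to split into linear factors, each coming from a point of $K$.

Two ingredients are borrowed. The exclusion of compact subvarieties by an exact K\"ahler form is the idea of [B] and [L]. The principle that an algebraic congruence of order one has only very degenerate focal points goes back to Kummer; our congruences need not be algebraic.

In \S1 we collect the basic formulas. In \S2 we factor the polynomial, and in \S3 we derive the warped product structure. Compact manifolds are treated in \S4.

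\section{Orthogonal complex structures}

Throughout, $n\ge3$. Let $Z$ be the manifold of orthogonal complex structures on $\R^{2n}$. The map $J\mapsto T^{0,1}=\{X+iJX\}$ identifies $Z$ with the variety of maximal isotropic subspaces of $\C^{2n}$. Here isotropy refers to the complex bilinear extension of the Euclidean product, which we denote by a dot.

The twistor space of a Riemannian $2n$-manifold is the associated bundle with fibre $Z$. An \emph{orthogonal complex structure} is a smooth section $J$ which is integrable. This is equivalent to
\begin{equation}\label{int}
\nabla_{JX}J=J\nabla_XJ ,
\end{equation}
and it depends only on the conformal class. On a conformally flat manifold, \eqref{int} says that $J$ is a holomorphic embedding into the twistor space. The twistor space of $S^{2n}$ is the projective manifold of maximal isotropic subspaces of $\C^{2n+2}$. These standard facts (see [S], [BSV]) give the following lemma.

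\begin{lem}\label{basic}
Let $J$ be an orthogonal complex structure on an open set $\Omega\subset S^{2n}$. Then $J$ is real analytic, and $(\Omega,J)$ admits a K\"ahler metric. If $\Omega\subset\R^{2n}$, then $J\colon(\Omega,J)\to Z$ is holomorphic.
\end{lem}

For $\xi\in S^{2n}$ put $g_\xi=|x-\xi|^{-4}g_{S^{2n}}$, where $|x-\xi|$ is the chordal distance. Up to a constant, this is the flat metric obtained by stereographic projection from $\xi$.

\begin{defn}
Let $\R^{2n}=B\oplus F$ be an orthogonal splitting, $J_B$ a constant orthogonal complex structure on $B$, and $\varphi$ a holomorphic map from $(B,J_B)$ to the manifold of orthogonal complex structures on $F$. The structure $J_{(z,f)}=J_B\oplus\varphi(z)$ is called a \emph{warped product}.
\end{defn}

A warped product satisfies \eqref{int}. If $B=\C$ and $F=\R^4$, then $\varphi$ is a meromorphic function.

For a tangent vector $w$ at $x$ define
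\[
A_x(w)X=(\nabla_XJ)w .
\]
By \eqref{int}, $A_x(w)$ is a complex linear endomorphism of $(T_x,J_x)$. It depends antilinearly on $w$, because $\nabla_XJ$ anticommutes with $J$. Since $\nabla_XJ$ and $J\nabla_XJ$ are skew, its image lies in the complex hyperplane $w^\perp=\{w,Jw\}^\perp$. Hence, for $w\neq 0$,
\begin{equation}\label{char}
\det\nolimits_\C(1+tA(w))=1+\sigma_1(w)t+\dots+\sigma_{n-1}(w)t^{n-1},
\end{equation}
where $\sigma_{n-1}(w)=\det_\C\bigl(A(w)|_{w^\perp}\bigr)$. If the metric is multiplied by $e^{2f}$, the formula for the change of the Levi-Civita connection shows that
\begin{equation}\label{change}
A(w)|_{w^\perp}\quad\text{is replaced by}\quad A(w)|_{w^\perp}+df(Jw)-i\,df(w).
\end{equation}

We shall use a classical divergence identity. Let $V$ be a vector field in a flat space, and let $e_k$ be the coefficient of $t^k$ in $\det_\R(1+t\nabla V)$. Since the Newton tensors of $\nabla V$ are divergence free,
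\begin{equation}\label{null}
e_k=\dv W_k,\qquad W_k=\frac1k\sum_{j=0}^{k-1}(-1)^je_{k-1-j}(\nabla V)^jV .
\end{equation}
We apply this to $V=Jw$ with $w$ constant. Then $\nabla V=A(w)$, so for real $t$
\begin{equation}\label{square}
\det\nolimits_\R(1+t\nabla V)=|\det\nolimits_\C(1+tA(w))|^2 .
\end{equation}

Let $\omega$ be the fundamental form. The Lee form $\theta$ is defined by $d\omega^{n-1}=\theta\wedge\omega^{n-1}$, and the metric is \emph{balanced} if $\theta=0$. Multiplying the metric by $u^{2/(n-1)}$ adds $2\,d\log u$ to $\theta$. So on a connected manifold two conformally related balanced metrics are proportional. In a flat space,
\begin{equation}\label{lee}
2\operatorname{Re}\sigma_1(w)=\dv(Jw)=\theta(Jw).
\end{equation}

The next formula is known (see [G]). We include its short proof.

\begin{lem}\label{scal}
The scalar curvature $s$ of a conformally flat Hermitian metric satisfies
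\[
\frac{2n-2}{2n-1}\,s=2d^*\theta+|\theta|^2 .
\]
\end{lem}

\begin{proof}
Suppose first that the metric is flat. We average \eqref{null}, with $k=2$ and $V=Jw$, over unit vectors $w$.

By \eqref{square}, $e_2=|\sigma_1|^2+2\operatorname{Re}\sigma_2$. The term $\sigma_2$ changes sign under $w\mapsto Jw$, and $4|\sigma_1|^2=\theta(w)^2+\theta(Jw)^2$ by \eqref{lee}. Thus $e_2$ has average $|\theta|^2/4n$.

Identify $\theta$ with a vector field. By \eqref{lee}, $(\dv V)V$ has average $\theta/2n$, and $\sum_a(\nabla_{e_a}J)e_a=J\theta$ for an orthonormal basis $(e_a)$. So $\nabla_VV=J(\nabla_wJ)w$ has average $-\theta/2n$. Hence $W_2$ has average $\theta/2n$, and $\dv\theta=|\theta|^2/2$. This is the flat case.

For $u^{2/(n-1)}$ times a flat metric, both sides of the formula are then equal to $-4u^{-(n+1)/(n-1)}\sum_a\partial_a^2u$.
\end{proof}

\section{The factorization of the focal polynomial}

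Let $J$ be an orthogonal complex structure on an open set $\Omega\subset\R^{2n}$. For $x\in\Omega$, the map
\[
w\longmapsto v=-J_xw+iw
\]
is an antilinear isomorphism from $(\R^{2n},J_x)$ onto $T^{0,1}_x$.

\begin{defn}
The \emph{focal polynomial} of $J$ at $x$ is the function $\Delta_x(v)=\det_\C(1-A_x(w))$ on $T^{0,1}_x$.
\end{defn}

By \eqref{char}, it is a holomorphic polynomial of degree at most $n-1$ with $\Delta_x(0)=1$. We write $\HH^2$ for two-dimensional Hausdorff measure.

\begin{thm}\label{pole}
Let $K\subset S^{2n}$ be a nonempty closed set with $\HH^2(K)=0$. If $n=4$, assume also that $K$ is totally disconnected. Let $J$ be an orthogonal complex structure on $\Omega=S^{2n}\setminus K$. Then there is a unique $\xi\in K$ for which $g_\xi$ is balanced. With respect to $g_\xi$, every $A_x(w)$ is nilpotent.
\end{thm}

We prove this in the rest of the section. The set $\Omega$ is connected. We place a point of $K$ at infinity, so that $\Omega\subset\R^{2n}$.

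By Lemma \ref{basic}, the spaces $E_x=\C^{2n}/T^{0,1}_x$ form a holomorphic vector bundle $E$ of rank $n$ over $(\Omega,J)$. For $y\in\C^{2n}$ put
\[
s_y(x)=y-x \bmod T^{0,1}_x .
\]
The derivative of $y-x$ along a vector $\bar X\in T^{0,1}_x$ is $-\bar X$, which vanishes in $E_x$. So $s_y(x)$ is holomorphic in $(x,y)$. Its zero set
\[
I=\{(x,y)\mid y\in x+T^{0,1}_x\}
\]
is a complex submanifold of $\Omega\times\C^{2n}$.

Real vectors give a complex linear isomorphism $(\R^{2n},J_x)\simeq E_x$. If $y=a+iw$, then under this isomorphism
\begin{equation}\label{real}
s_y(x)=a+J_xw-x .
\end{equation}
At a zero $x$ we have $y=x+v$, and the derivative of $s_y$ is $-(1-A_x(w))$. Thus the zero is degenerate exactly when $\Delta_x(v)=0$. In particular
\[
R=\{(x,x+v)\in I\mid \Delta_x(v)=0\}
\]
is an analytic subset of $I$.

For $w\ne0$, the real points of the null cone with vertex $y=a+iw$ form a $(2n-2)$-sphere
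\begin{align*}
\Sigma_y&=\{x\in\R^{2n}\mid (x-y)\cdot(x-y)=0\}\\
&=\{x\mid |x-a|=|w|,\ x-a\perp w\}.
\end{align*}

\begin{lem}\label{one}
If $\Sigma_y\subset\Omega$, then $s_y$ has exactly one zero, and this zero is nondegenerate.
\end{lem}

\begin{proof}
Write $\Sigma=\Sigma_y$. The map $G(x)=a+J_xw$ sends $\Omega$ into $\Sigma$. By \eqref{real}, its fixed points are the zeros of $s_y$. They form a compact analytic set contained in $\Sigma$.

Let $U\subset\Omega$ be a tubular neighbourhood of $\Sigma$. Since $H^2(U;\R)=0$, the K\"ahler form of Lemma \ref{basic} is exact on $U$. So $U$ contains no compact analytic set of positive dimension, and $s_y$ has finitely many zeros.

The fixed point index of $G$ at a zero is the multiplicity of $s_y$ there. This is a positive integer, equal to one exactly when the zero is nondegenerate. By the Lefschetz--Hopf theorem for $G\colon U\to U$, which has compact image, the sum of the multiplicities is $1+k$, where $k$ is the degree of $G\colon\Sigma\to\Sigma$. It remains to show that $k=0$.

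Replacing $w$ by $-w$ preserves $\Sigma$ and composes $G$ with the antipodal map, which has degree $-1$. So $1-k\ge0$ as well as $1+k\ge0$, that is, $|k|\le1$.

The fibre of $G^*T\Sigma$ at $x$ is $\{w,J_xw\}^\perp$. Hence $G^*T\Sigma$ is a complex bundle of rank $n-1$ on $\Sigma$, with top Chern number $\pm2k$.
\begin{itemize}
\item If $n\ge5$, Bott's theorem says that this number is divisible by $(n-2)!\ge6$. So $k=0$.
\item If $n=3$, the underlying real bundle is stably trivial, so $0=p_1=-2c_2$ and $k=0$.
\item If $n=4$, Alexander duality gives $H_6(\Omega)\simeq\check H^1(K)=0$. Since $G$ is defined on all of $\Omega$, again $k=0$. \qedhere
\end{itemize}
\end{proof}

For $x\in\Omega$ and $\xi\in\R^{2n}\setminus\{x\}$, define an affine function on $T^{0,1}_x$ by
\[
\ell_{x,\xi}(v)=1-2\,\frac{(\xi-x)\cdot v}{|\xi-x|^2},
\]
and put $\ell_{x,\infty}=1$. Distinct points $\xi$ give distinct functions. Since $v\cdot v=0$, we have for $v\ne0$
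\begin{equation}\label{hyper}
\xi\in\Sigma_{x+v}\iff \ell_{x,\xi}(v)=0 .
\end{equation}

\begin{lem}\label{factor}
For each $x\in\Omega$ there are $\xi_1(x),\dots,\xi_{n-1}(x)\in K$ such that $\Delta_x=\prod_j\ell_{x,\xi_j(x)}$.
\end{lem}

\begin{proof}
If $\Delta_x(v)=0$, then $x$ is a degenerate zero of $s_{x+v}$. By Lemma \ref{one}, the sphere $\Sigma_{x+v}$ meets $K$. So by \eqref{hyper}, the zero set of $\Delta_x$ is covered by the hyperplanes $\{\ell_{x,\xi}=0\}$ with $\xi\in K\setminus\{\infty\}$. It suffices to show that each irreducible component $Y$ of this zero set is one of these hyperplanes.

Suppose that $Y$ is not. Choose an irreducible algebraic curve in $Y$ through finitely many points which span the affine hull of $Y$. Let $c(t)$ be a local parametrization of it by a disc $D$, and put
\[
h(\xi,t)=\ell_{x,\xi}(c(t)).
\]
For each $\xi\in K\setminus\{\infty\}$, the holomorphic function $h(\xi,\cdot)$ is not identically zero. On the other hand, every $t\in D$ is a zero of one of these functions.

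Consider the pairs $(\xi,t)$ at which $h(\xi,\cdot)$ vanishes to order exactly $m$. By the implicit function theorem applied to $\partial_t^{m-1}h$, they lie locally on the graph of a smooth function $t=t(\xi)$. Thus $D$ is covered by countably many smooth images of subsets of $K$. Since $\HH^2(K)=0$, the disc has zero area, which is absurd.
\end{proof}

\begin{lem}\label{const}
The points $\xi_j$ can be chosen independently of $x$.
\end{lem}

\begin{proof}
We work near a point where the number of distinct factors is maximal. There the multiplicities are constant, by continuity of roots. Restricting $\Delta_x$ to general lines, we see that the factors depend smoothly on $x$. After passing to a smaller open set, each $\xi_j$ is either identically $\infty$ or a smooth map $\xi(x)$ into $K\cap\R^{2n}$. We show that such a map is locally constant.

The set
\[
R_\xi=\{(x,y)\in I\mid(\xi(x)-y)\cdot(\xi(x)-y)=0\}
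\]
is a smooth bundle of affine hyperplanes over our open set. Away from the other factors it coincides with the analytic set $R$. So its tangent spaces are complex on a dense subset, and hence everywhere. Thus $R_\xi$ is a complex submanifold of $I$, and its projection to $\Omega$ is a holomorphic submersion.

Lift $\bar X=X+iJX$ to a tangent vector of $R_\xi$ of type $(0,1)$, and differentiate the defining equation. Since $y$ is holomorphic on $I$, we obtain
\[
(\xi(x)-y)\cdot d\xi(\bar X)=0
\]
for every $y$ in the fibre of $R_\xi$ over $x$.

The vectors $\xi(x)-y$ are null, and they fill an affine space of dimension $n-1$. This space does not contain $0$, because $x$ is the only real point of $x+T^{0,1}_x$. So they span a maximal isotropic subspace of $\C^{2n}$. Such a subspace is its own orthogonal complement, and therefore $d\xi(\bar X)$ is null.

This means that $d\xi(X)$ and $d\xi(JX)$ are orthogonal and have the same length. If they were nonzero, the image of $\xi$ would contain a piece of a surface, contrary to $\HH^2(K)=0$. Hence $d\xi=0$.

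The identity $\Delta_x=\prod_j\ell_{x,\xi_j}$ now holds with constant $\xi_j$ on an open set. Both sides are real analytic in $(x,w)$, so it holds on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pole}]
Put $u=\prod_{\xi_j\ne\infty}|x-\xi_j|^{-2}$. The linear terms in Lemma \ref{const} give $\sigma_1(w)=\nabla\log u\cdot v$. Taking real parts and using \eqref{lee}, we get
\begin{equation}\label{thetau}
\theta=-2\,d\log u .
\end{equation}
So $u^{2/(n-1)}dx^2$ is balanced. By Lemma \ref{scal} it is scalar-flat, and $u$ is harmonic.

If a finite point $\xi$ occurs $m$ times among the $\xi_j$, the leading term of $u$ at $\xi$ is a multiple of $|x-\xi|^{-2m}$. This term must be harmonic, so $m=n-1$. Therefore $u=1$, or $u=|x-\xi|^{2-2n}$ with $\xi\in K$. In both cases the balanced metric is a multiple of $g_\xi$ for some $\xi\in K$. The point is unique, because the metrics $g_\xi$ are pairwise non-proportional.

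Now place this point at infinity and repeat the argument. Then $\theta=0$, so $u$ is constant by \eqref{thetau}, and all $\xi_j$ are $\infty$. Hence $\det_\C(1-A_x(w))=1$ for all $w$, and every $A_x(w)$ is nilpotent.
\end{proof}

\section{The structure of warped products}

In dimension six, the nilpotency in Theorem \ref{pole} determines $J$.

\begin{thm}\label{six}
Let $K\subset S^6$ be a nonempty closed set with $\HH^2(K)=0$, and let $J$ be an orthogonal complex structure on $S^6\setminus K$. Then there is $\xi\in K$ such that $J$ extends to $S^6\setminus\{\xi\}$. In stereographic coordinates from $\xi$, it is a warped product on $\C\times\R^4$ given by a meromorphic function on $\C$.
\end{thm}

Let $\xi$ be the point of Theorem \ref{pole}. We place it at infinity and put $\Omega=\R^6\setminus K$.

\begin{lem}\label{rank}
Suppose that $dJ\ne0$ at $x\in\Omega$. Then there is a complex line $L_x\subset(\R^6,J_x)$ such that $\nabla_XJ=0$ exactly for $X\perp L_x$, and $\ker\nabla_XJ=L_x$ for all other $X$.
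\end{lem}

\begin{proof}
Identify $(\R^6,J_x)$ unitarily with $\C^3$. The skew antilinear endomorphisms are the maps $w\mapsto p\times\bar w$ with $p\in\C^3$. By \eqref{int} there is therefore a complex matrix $N$ such that
\[
A(w)X=NX\times\bar w .
\]
The trace of $A(w)$ vanishes for all $w$, so $N$ is symmetric.

The adjugate of $X\mapsto X\times\bar w$ is $\bar w\,\bar w^{\,t}$. Hence $\sigma_2(w)=\bar w^{\,t}\adj(N)\bar w$. This also vanishes for all $w$, and $\adj(N)$ is symmetric, so $\adj(N)=0$. Thus $N$ has rank one, and $N=qq^t$ for some $q\ne0$. The line $L_x=\C\bar q$ has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{six}]
We may assume that $J$ is not constant. Near a point where $dJ\ne0$, the holomorphic map $J$ has rank one. So $J=\varphi\circ t$, where $t$ is a holomorphic submersion with connected fibres onto a disc, and $\varphi$ is a holomorphic embedding of the disc in $Z$.

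Regard $\varphi'(t)$ as a map $T^{0,1}\to\C^6/T^{0,1}$. By Lemma \ref{rank}, its kernel is the $(0,1)$-part of $L_x$. Hence $L_x=L_t$ depends only on $t$. It is spanned by the real and imaginary parts of a holomorphic vector $\nu(t)\in T^{0,1}_t$. The equation $\varphi'(t)\nu=0$ means that
\begin{equation}\label{nu}
\nu'(t)\in T^{0,1}_t .
\end{equation}

The tangent space of a level set of $t$ is the constant space $L_t^\perp$. So the level set is an open part of an affine four-plane $\Pi_t$. The set $\Pi_t\cap\Omega$ is connected, because $\HH^2(K)=0$. By analyticity, $J=\varphi(t)$ on all of $\Pi_t\cap\Omega$.

Suppose that $\nu(t)$ and $\nu'(t)$ are independent for some $t$. By \eqref{nu}, the vectors $\nu,\nu',\bar\nu,\bar\nu'$ are then independent. So $L_t\cap L_{t'}=0$ for all $t'\ne t$ close to $t$. It follows that $\Pi_t\cap\Pi_{t'}$ is an affine two-plane. This plane is not contained in $K$, and at a point of it outside $K$ we get $\varphi(t)=J=\varphi(t')$. This is a contradiction. Hence $L_t$ is a fixed plane $L$.

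By analyticity, the identities
\[
\nabla_XJ=0\quad(X\in L^\perp),\qquad(\nabla J)w=0\quad(w\in L)
\]
hold on $\Omega$. The second shows that $J$ preserves $L$ and is constant on it. The first shows that $J$ is constant on each of the nonempty connected sets $(z+L^\perp)\cap\Omega$. So $J|_{L^\perp}$ is a function of $z$ defined on all of $L\simeq\C$, and it is holomorphic by Lemma \ref{basic}.
\end{proof}

\begin{rem}
The hypothesis on $K$ cannot be weakened to $\HH^2(K)<\infty$. Pull back a constant structure on $\R^4$ by the inversion, and take the product with $\C$. The result is an orthogonal complex structure on the complement of a round two-sphere in $S^6$, and it extends to no point of that sphere.
\end{rem}

For periodic structures the conclusion holds in all dimensions. The case $n=3$ of the next theorem is due to [KYZ].

\begin{thm}\label{torus}
An orthogonal complex structure on a flat $2n$-torus lifts to a warped product on $\R^{2n}$.
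\end{thm}

\begin{proof}
By Theorem \ref{pole} with $K=\{\infty\}$, we have $d^*\omega=0$. Define nonnegative symmetric endomorphisms $\beta$ and $\gamma$ by
\[
\langle\beta X,Y\rangle=\langle\nabla_XJ,\nabla_YJ\rangle,\qquad
\gamma=-\sum_a(\nabla_{e_a}J)^2 .
\]
Both commute with $J$. The form $b=\langle J\beta\,\cdot,\cdot\rangle$ is a multiple of the pull-back of the K\"ahler form of $Z$, so it is closed. On the flat torus we therefore have
\[
\int\langle\nabla^*\nabla\omega,b\rangle=\int\langle d^*\omega,d^*b\rangle+\langle d\omega,db\rangle=0 .
\]

Differentiating $J^2=-1$ twice shows that the part of $\nabla^*\nabla J$ which commutes with $J$ is $J\gamma$. So the integrand on the left is a positive multiple of $\tr(\gamma\beta)\ge0$, and hence $\beta\gamma=0$. In other words, the span $F_x$ of the images of all $\nabla_XJ$ lies in $\ker dJ_x$.

Work on an open set where $dJ$ has maximal rank. There the image of $dJ$, and hence $F_x$, is locally constant along the level sets of $J$. So $J$ is constant on $x+F_x$, first near $x$ and then everywhere by analyticity. By continuity it is constant on the closure of $x+F_x$ in the torus. This closure is the image of $x+V_x$ for a rational subspace $V_x\supset F_x$.

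There are only countably many rational subspaces. By Baire's theorem, one of them, $V$, occurs for a dense set of points in some open set. The conditions $dJ_x(V)=0$ and $F_x\subset V$ then hold on that open set, and so everywhere. Since $\nabla_XJ$ is skew, the second condition says that $Jw$ is constant for $w\in V^\perp$.

Thus $B=V^\perp+JV^\perp$ is a fixed invariant subspace on which $J$ is constant. Moreover $J$ is invariant under translation by $B^\perp\subset V$. By Lemma \ref{basic}, $J$ is a warped product for the splitting $B\oplus B^\perp$.
\end{proof}

\section{Compact conformally flat manifolds}

\begin{thm}\label{compact}
Let $(M,g,J)$ be a compact connected conformally flat Hermitian manifold of real dimension six. Then one of the following holds.
\begin{enumerate}
\item The metric $g$ is conformal to a flat metric. A finite cover of $M$ is a flat torus, on which $J$ is constant or is the warped product given by an elliptic function.
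\item As a conformal and complex manifold, $M$ is the quotient of the standard $\C^3\setminus\{0\}$ by a discrete subgroup of $\R_+\times U(3)$.
\end{enumerate}
\end{thm}

We begin with a compact connected conformally flat Hermitian manifold $M$ of any dimension $2n\ge6$. By Lemma \ref{scal}, every metric in the conformal class has nonnegative total scalar curvature. So the class contains a metric with $s\ge0$.

We use three known results.
\begin{enumerate}
\item[(a)] (Schoen--Yau [SY]; see also [LUY].) For a compact conformally flat manifold with $s\ge0$, the developing map embeds the universal cover as a domain $\Omega\subset S^{2n}$. Its complement $\Lambda$ has zero Newtonian capacity, and in particular zero volume.
\end{enumerate}
Thus $M=\Omega/\Gamma$ for a discrete group $\Gamma$ of M\"obius transformations preserving $J$. Since $\Omega$ is dense and the quotient is compact, $\Lambda$ is the limit set of $\Gamma$. It is infinite or has at most two points. In the first case $\Gamma$ is called non-elementary, and it fixes no point of the sphere. Let $\delta$ be its critical exponent, so that $\sum_{\gamma\in\Gamma}|\gamma'(x)|^p$ converges locally uniformly on $\Omega$ for $p>\delta$.
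\begin{enumerate}
\item[(b)] (Nayatani [N].) If $\Gamma$ is non-elementary, the Yamabe constant of $\Omega/\Gamma$ has the sign of $n-1-\delta$.
\item[(c)] (Patterson, Sullivan [Su].) If $\Gamma$ is non-elementary, there is a finite measure $\mu$ with support $\Lambda$ such that $\mu(\gamma S)=\int_S|\gamma'|^\delta d\mu$ for all $\gamma\in\Gamma$ and all Borel sets $S$.
\end{enumerate}

\begin{thm}\label{exponent}
Suppose that $\Gamma$ is non-elementary. If $n\ne4$, then $2<\delta\le n-1$. If $n=4$, then $1\le\delta\le3$ and $\delta\ne2$. In particular, $\Gamma$ is elementary when $n=3$.
\end{thm}

\begin{proof}
The upper bound follows from (b).

\emph{The case $\delta<2$.} We first recall why $\dim_H\Lambda\le\delta$. Let $D\subset\Omega$ be a compact set whose translates cover $\Omega$. For $x\in D$ and distinct $\xi,\eta\in\Lambda$ we have
\[
\frac{|\gamma x-\gamma\xi|\,|\gamma x-\gamma\eta|}{|\gamma\xi-\gamma\eta|}
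=|\gamma'(x)|\,\frac{|x-\xi|\,|x-\eta|}{|\xi-\eta|}.
\]
Choose $\gamma\xi$ to be a point of $\Lambda$ nearest to $\gamma x$, and $\gamma\eta$ to be a point of $\Lambda$ farthest from $\gamma\xi$. This gives $|\gamma'(x)|\le C\operatorname{dist}(\gamma x,\Lambda)$. Since $\Lambda$ has zero volume, for $\delta<p<2$ the volume of its $\varepsilon$-neighbourhood is at most
\[
\sum_\gamma\int_{D\cap\{|\gamma'|\le C\varepsilon\}}|\gamma'|^{2n}\le C'\varepsilon^{2n-p}.
\]
Hence $\dim_H\Lambda\le\delta$. In particular $\HH^2(\Lambda)=0$, and $\Lambda$ is totally disconnected if $\delta<1$.

If $n\ne4$ or $\delta<1$, Theorem \ref{pole} now applies with $K=\Lambda$. The point it gives is unique, so it is fixed by $\Gamma$. This is impossible.

\emph{The case $\delta=2$.} Let $g_0$ be a flat metric in the conformal class. For a parallel unit vector field $w$, let $W_{2n-2}$ be the field \eqref{null} associated with $V=Jw$. Define a $(2n-1)$-form $\alpha(g_0)$ by contracting $W_{2n-2}$ into the volume form and averaging over $w$. By \eqref{char}, \eqref{null} and \eqref{square},
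\begin{equation}\label{pos}
d\alpha(g_0)=\Bigl(\operatorname*{average}_{|w|=1}|\sigma_{n-1}(w)|^2\Bigr)\operatorname{vol}_{g_0}.
\end{equation}

The form $\alpha(g_0)$ is built naturally from $g_0$ and $J$. If $g_0$ is replaced by $\lambda^2g_0$ with $\lambda$ constant, then $W_{2n-2}$ is multiplied by $\lambda^{2-2n}$ and the volume form by $\lambda^{2n}$. So $\alpha(\lambda^2g_0)=\lambda^2\alpha(g_0)$. Since $\gamma^*g_{\gamma\xi}=|\gamma'(\xi)|^{-2}g_\xi$, it follows from (c) that
\[
\alpha=\int_\Lambda\alpha(g_\xi)\,d\mu(\xi)
\]
is a smooth $\Gamma$-invariant form on $\Omega$.

By Stokes' theorem, $\int_Md\alpha=0$. By \eqref{pos} and continuity, $\sigma_{n-1}$ therefore vanishes identically for the metric $g_\xi$, for every $\xi\in\Lambda$.

Fix $x\in\Omega$ and write $g_\xi=e^{2f_\xi}g_{S^{2n}}$. The covectors $df_\xi$ at $x$ are distinct for distinct $\xi$. So we can choose $n$ points $\xi\in\Lambda$ and a vector $w$ for which the $n$ numbers
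\[
-df_\xi(Jw)+i\,df_\xi(w)
\]
are distinct. By \eqref{change}, each of them is an eigenvalue of the operator $A_x(w)|_{w^\perp}$ of the round metric. But $w^\perp$ has complex dimension $n-1$. This contradiction shows that $\delta\ne2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
By Theorem \ref{exponent}, $\Lambda$ has at most two points. It is not empty, since $S^6$ carries no K\"ahler metric (Lemma \ref{basic}). Let $\xi\in\Lambda$ be the point given by Theorem \ref{pole}. It is fixed by $\Gamma$, and we place it at infinity. Then $\Gamma$ acts by similarities, and by Theorem \ref{six}, $J$ is a warped product on all of $\R^6$, given by a meromorphic function $\varphi$.

Suppose that $\Lambda=\{\infty\}$. Then $\Gamma$ acts freely on $\R^6$, so it consists of isometries. By Bieberbach's theorem it contains a lattice of translations of finite index. The function $\varphi$ is invariant under the projection of this lattice to $\C$, and this projection spans $\C$ over $\R$. So $\varphi$ is constant or elliptic, and (1) holds.

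Suppose that $\Lambda=\{0,\infty\}$. Then $\Gamma\subset\R_+\times O(6)$. Since $M$ is compact, $\Gamma$ contains an element $\gamma$ with scale factor $\lambda<1$. The invariance of $J$ gives
\[
|\nabla J|(x)=\lambda^k|\nabla J|(\gamma^kx).
\]
The right side tends to zero as $k\to\infty$, because $J$ is smooth at the origin. Hence $J$ is constant, $\Gamma\subset\R_+\times U(3)$, and (2) holds.
\end{proof}

\begin{rem}
For $n\ge4$, we do not know whether the exponents allowed by Theorem \ref{exponent} occur. The extra hypothesis for $n=4$ enters only in Lemma \ref{one}, where the almost complex structure of $S^6$ leaves room for $k=\pm1$.
\end{rem}

\end{document}
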